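\documentclass[oneside,leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathcal C}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\1{{\mathbf 1}}
\def\8{\infty}
\renewcommand{\a}{\alpha}
\renewcommand{\d}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Heavy tails and stable limits at the critical point]{Heavy tails and stable limits for the directed polymer recursion at the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the recursion $X_n=P(A_nX_{n-1})$ on $\Z^d$, $d\ge3$, where $P$ averages over nearest neighbours and the multipliers $A_n(x)$ are i.i.d. Its solution is the partition function of the directed polymer. At the critical temperature the stationary solution has a tail of order $t^{-\a}$, $\a=1+2/d$, but the size and the law of the fluctuations were unknown. We prove that spatial averages of $X_n$ fluctuate on the scale $(\log n)^{-2/\a}$ and converge to the solution of the heat equation with additive $\a$-stable noise. The intensity of the noise is explicit and does not depend on the law of $A$. The polymer martingale converges at the rate $(\log n)^{-1/\a}$, with a stable limit, and its $\a$-th moment grows like $\log n$.
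\end{abstract}

\maketitle

\section{Introduction}
\subsection{Random difference equation}
The basic example of a recursion that produces a power law from light tailed coefficients is $X_n=A_nX_{n-1}+B_n$. If $\E A^\a=1$ and the usual side conditions hold, then by the theorem of Kesten \cite{K} and Goldie \cite{G} its stationary solution satisfies
$$\lim_{t\to\8}t^\a\P[X>t]=C_+ .$$
Buraczewski and Damek \cite{BD} gave a short proof that $C_+>0$ when $X$ is unbounded above. They stop the products $A_1\cdots A_n$ at a high level and then restart the recursion. The level $t$ is reached after a time of order $\log t$, see \cite{BCDZ}. Large values therefore come in short clusters, and for $\a<2$ a sum of $N$ terms has stable fluctuations of size $N^{1/\a}$. For these results and their matrix versions see \cite{BDM,GL}.

In this paper we study an infinite dimensional recursion for which the time needed to reach $t$ is a random power of $t$. This changes the size of the fluctuations and makes their intensity universal.

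\subsection{Linear recursions on the lattice}
Let $d\ge3$, let $P$ be the transition operator of the simple random walk on $\Z^d$, and let $A_n(x)$, $n\ge1$, $x\in\Z^d$, be independent copies of a positive random variable $A$ with mean one. Consider
\begin{equation}\label{rec}
X_n=P(A_nX_{n-1}),\qquad X_0\equiv1 .
\end{equation}
This is the discrete stochastic heat equation. The associated backward process is
$$Z_0=\d_0,\qquad Z_n=A_n\,PZ_{n-1},\qquad W_n=\sum_xZ_n(x).$$
The martingale $W_n$ is the normalized partition function of the directed polymer, and it has the law of $X_n(0)$. One says that weak disorder holds if $W=\lim W_n>0$ a.s. Put $p^*=\sup\{p:\sup_n\E W_n^p<\8\}$. Junk and Lacoin \cite[Theorem 2.1]{JL2} proved the following.

\begin{thm}\label{thm:JL}
Assume that $A$ is not constant, that $\E A^p<\8$ for all $p>0$, and that weak disorder holds. Then, as $t\to\8$,
$$\P[W>t]\asymp\P\big[\sup_nW_n>t\big]\asymp\P\big[\sup_{n,x}Z_n(x)>t\big]\asymp t^{-p^*}.$$
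\end{thm}

For $A=e^{\beta\xi}/\E e^{\beta\xi}$ there is a critical value $\beta_c$ such that weak disorder holds for $\beta<\beta_c$ and fails for $\beta>\beta_c$, see \cite{CY} and the survey \cite{Zy}. If $\beta_c<\8$, then at $\beta_c$ weak disorder still holds and $p^*=1+2/d$. This is proved in \cite{JL1} for $\xi$ bounded above. For general $\xi$ one combines \cite{JL3} with \cite{J3}, as explained in \cite[Section 2.4]{JL2}.

When $W_n$ is bounded in $L^2$, the fluctuations of $X_n$ and of $(W-W_n)/W_n$ are Gaussian \cite{CN,CNN,LZ}. In the rest of the weak disorder phase, averages of $X_n-1$ on the diffusive scale have size $n^{-d/2+(d+2)/(2p^*)+o(1)}$, see \cite{J2,JL2}. At $\beta_c$ this says only that they decay more slowly than any power of $n$. It is also known that the free energy vanishes at $\beta_c$ faster than any power \cite{La}, and that the local limit theorem holds there \cite{JL4}.

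In \cite{JL2} Junk and Lacoin ask what distinguishes $\beta_c$ from smaller values of $\beta$. They conjecture that $\E W_n^{p^*}=n^{o(1)}$ at $\beta_c$, and they leave open the order and the limit law of the fluctuations. We settle these questions at the critical point.

\section{Main results}
Throughout, $\a=1+2/d$, $\E A=1$ and $\E A^p<\8$ for every real $p$. Our standing hypothesis is criticality:
\begin{equation}\label{crit}
\P[W>0]=1\qquad\mbox{and}\qquad p^*=\a .
\end{equation}
For $f\in\ell^1(\Z^d)$ put $f_0=f$, $f_n=A_nPf_{n-1}$, $W_n(f)=\sum_xf_n(x)$ and $W(f)=W_\8(f)=\lim W_n(f)$. For fixed $n$, the families $W_n(f)$ and $\sum_xf(x)X_n(x)$ have the same law. Let $p_n=P^n\d_0$.

The key result concerns the Kesten--Goldie constant of a spatial average.

\begin{thm}\label{thm:main}
The limits $\lambda_n=\lim_{t\to\8}t^\a\P[W(p_n)>t]$ exist and are positive, and
$$\lim_{n\to\8}\lambda_n\log n=\frac4{d+2}.$$
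\end{thm}

We write $C_+=\lambda_0$ for the constant of $W$ itself.

\begin{thm}\label{thm:finite}
If $n,t\to\8$ and $\log t/\log n\to\gamma\in(0,\8)$, then
$$t^\a\,\P[W_n>t]\to C_+e^{-4\gamma/d}.$$
Moreover $\E W_n^\a\sim\frac{d+2}4\,C_+\log n$.
\end{thm}

To state the limit theorem put
$$K_\a=\frac{\Gamma(2-\a)}{\a-1},\qquad J=\lim_{n\to\8}n\|p_n\|_\a^\a=\frac{2^{2/d}d}{2\pi\a^{d/2}},\qquad \mathfrak c=\frac4{(d+2)J}.$$
Let $L$ be the centered stable white noise on $\R_+\times\R^d$ with L\'evy measure $\mathfrak c\,\a z^{-\a-1}dz$ on $(0,\8)$. Thus $\E\exp(-\int g\,dL)=\exp(K_\a\mathfrak c\int g^\a)$ for $g\ge0$. Let $\mathsf P_u=e^{u\Delta/2d}$.

\begin{thm}\label{thm:stable}
{\rm(a)} Jointly for any finite family of functions $\varphi\in C_c(\R^d)$,
$$\frac{(\log n)^{2/\a}}{n^{d/2}}\sum_x\varphi\Big(\frac x{\sqrt n}\Big)\big(X_n(x)-1\big)\ \xrightarrow{\ d\ }\ \int_0^1\!\!\int_{\R^d}\mathsf P_{1-u}\varphi(x)\,L(du,dx).$$
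{\rm(b)} The sequence $(\log n)^{1/\a}(W-W_n)/W_n$ converges in law to the centered stable variable with L\'evy measure $\frac4{d+2}\a z^{-\a-1}dz$ on $(0,\8)$.
\end{thm}

\begin{rem}
The proof follows this picture. If $W$ is very large, the mass $W_k$ grows in bursts. They are separated by pauses, during which $Z_k$ spreads out. Pauses longer than $n=e^{2s/d}$ occur at rate $\eps(s)=\a\lambda_n$ per unit of $\log W_k$.

Now place the initial mass on a flat background of density one. Such a pause at height $e^y$ lowers the density to $e^{y-s}$, so if $y<s$ the mass is lost in the background. Hence the weight $\nu(s)$ of surviving up to height $e^s$ satisfies $\nu'\approx-\eps\nu$. A pause ends when a new burst emerges from the spread mass, so $\eps'\approx-K_0\nu$ for a constant $K_0$. Since $\eps$ and $\nu$ vanish at infinity, $\eps\sim2/s$.

These are the equations of a Kosterlitz--Thouless flow, which also arise in the depinning model of Derrida and Retaux \cite{DR}. An analogy with pinning was proposed in \cite[Section 2.5]{JL2}.
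\end{rem}

Sections \ref{sec:pre} and \ref{sec:h} prepare the tools. The picture is made rigorous in Sections \ref{sec:pass} and \ref{sec:proof}, and Theorems \ref{thm:finite} and \ref{thm:stable} are deduced in Section \ref{sec:app}.

\section{Preliminary estimates}\label{sec:pre}
We write $|f|$ for the $\ell^1$ norm, $\F_n$ for the natural filtration and $\om(z)=z^2\wedge1$. Let $\C$ be the set of nonnegative summable functions supported either on the even or on the odd sites. Put $M(f)=\sup_k|f_k|$ and $\tau_t=\inf\{k:|f_k|>t\}$. If a stopping time $\sigma$ is infinite, we set $f_\sigma=0$, and quantities evaluated at $\sigma$ are zero.

Weak $L^\a$ is normable, so Theorem \ref{thm:JL} gives, for all $f\in\ell^1$ and $t>0$,
\begin{equation}\label{up}
\P[M(f)>t]\le\E\om(M(f)/t)\le C|f|^\a t^{-\a}.
\end{equation}
It also gives $\P[W(f)>t]\ge c(\|f\|_\8/t)^\a$ for $f\in\C$ and $t\ge\|f\|_\8$.

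For $f\in\C$ define the \emph{ladder chain} $F_j=f_{\sigma_j}$, where $\sigma_0=0$ and $\sigma_{j+1}=\inf\{k>\sigma_j:|f_k|>2|F_j|\}$. Parts (c) and (d) of the next lemma are variants of estimates in \cite{JL2} and \cite{J1}.

\begin{lem}\label{lem:basic}
Let $f\in\C$, $|f|=1$ and $p\ge2$.
\begin{itemize}
\item[(a)] $\sup_k|W_k(f)-1|\to0$ in probability, uniformly as $\|f\|_\8\to0$.
\item[(b)] $\E|F_1|^p\le C_p$. There is $\theta>0$ such that $\E|F_1|^4\le\frac12$ if $\|f\|_\8<\theta$.
\item[(c)] $\E|f_{\tau_t}|^p\le C_p\E(M(f)\wedge t)^p$ for $t\ge1$.
\item[(d)] $\sup_n\E W_n^{-a}<\8$ for some $a>0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We have $\E|W(f)-W_m(f)|\le\E|W-W_m|\to0$ and $\mathrm{Var}\,W_m(f)\le C_m\|f\|_\8$. Apply Doob's inequality.

(b) Let $Y=|f_1|$ and $Q(f)=\|Pf\|_2^2/|f|^2$. Then $\mathrm{Var}\,Y=Q\,\mathrm{Var}A$ and $\E|Y-1|^p\le C_pQ^{p/2}$. By the Cauchy--Schwarz inequality, $2-2\E\sqrt Y=\E(\sqrt Y-1)^2\ge cQ$. Summing along the trajectory,
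\begin{equation}\label{qv}
\sum_k\E\big[|f_k|^{1/2}Q(f_k)\big]\le C .
\end{equation}
Since $\E[Y^p;Y>2]\le C_pQ$, this gives $\E[|F_1|^p;|F_1|>4]\le C_p$. The second claim now follows from (a).

(c) We have $|f_{\tau_t}|^p\le\sum_j(2^p|F_j|^p+|F_{j+1}|^p)1_{\{|F_j|\le t\}}$. Use (b) and the geometric growth of $|F_j|$.

(d) Let $\sigma=\inf\{k:W_k<\frac12\}$. By uniform integrability $\P[\sigma<\8]<1$. Also $\E[Y^{-1};Y<\frac12]\le C(\E(Y-1)^4)^{1/2}\le CQ$, so $\E[W_\sigma^{-1};\sigma<\8]<\8$ by \eqref{qv}. Hence $b=\E[W_\sigma^{-a};\sigma<\8]<1$ for small $a$. Jensen's inequality at time $\sigma$ gives $\E W_n^{-a}\le2^a+b\,\E W_n^{-a}$.
\end{proof}

We call a nonzero $f\in\C$ \emph{peaked} if $\|f\|_\8\ge\theta|f|$. From (c) and \eqref{up},
\begin{equation}\label{over}
\E|f_{\tau_t}|^p\le C_pt^{p-\a}|f|^\a,\qquad p\ge\a,\ t\ge|f| .
\end{equation}
The next bound is related to the local limit theorems of \cite{J3,JL4}. We prove it directly.

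\begin{lem}\label{lem:spread}
For every $K$, $\ \E\big[\|Z_n\|_\a^\a;W_n\le n^K\big]\le n^{-1+o(1)}$.
\end{lem}

\begin{proof}
Fix $1<q<\a<p'<p$. By Theorem \ref{thm:JL} there are $t_0>1$ and $l_0$ with $\P[\max_{k\le l_0}\|Z_k\|_\8>t_0]\ge t_0^{-p'}$. Restarting from the maximum, we get
$$\P\big[\max_{k\le l}W_k>2/v\big]\ge cv^{p'},\qquad 0<v\le1,$$
with some $l\le C\log(2/v)$.

Let $|f|=1$ and $N_k=\#\{x:f_k(x)>v\}1_{\{k<\sigma_1\}}$, so that $N_k\le2/v$. Among these sites choose $cl^{-d}N_k$ at mutual distance larger than $2l$. They evolve independently for $l$ steps, and so
$$\P[k<\sigma_1\le k+l\,|\,\F_k]\ge cl^{-d}v^{p'}N_k .$$
Thus $\sum_k\E N_k\le Cl^{d+1}v^{-p'}$. Integration in $v$ gives $\E\sum_{k<\sigma_1}\|f_k\|_p^p\le C$.

Put $\vartheta=(q-1)/(p-1)$. By H\"older's inequality, $\E\sum_{k<\sigma_1\wedge n}\|f_k\|_q^q\le Cn^{1-\vartheta}$. Apply this at each ladder epoch. Since $\sum_j\E|F_j|^q<\8$, the numbers $u_k=\E\|Z_k\|_q^q$ satisfy $\sum_{k<n}u_k\le Cn^{1-\vartheta}$. By Minkowski's inequality $u_n\le u_k\,\E W_{n-k}^q\le Cu_k$, so $u_n\le Cn^{-\vartheta}$. Finally $\|Z_n\|_\a^\a\le W_n^{\a-q}\|Z_n\|_q^q$. Let $p$ and $q$ tend to $\a$.
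\end{proof}

\section{The limiting constant}\label{sec:h}
We need the constant in the tail of $W(f)$, with an error that is small relative to this constant even when $f$ is spread out. Translations are understood to act on $\C$.

\begin{lem}\label{lem:h}
There is a translation invariant, $\a$-homogeneous function $h$ on $\C$ such that for all $\eta>0$, $f\in\C$ and $t>0$,
\begin{equation}\label{rel}
\big|\P[W(f)>t]-h(f)t^{-\a}\big|\le\eta h(f)t^{-\a}+C_\eta(|f|/t)^4 .
\end{equation}
Moreover $h(f)=\E h(f_\sigma)$ for every $t$ and every stopping time $\sigma\le\tau_t$, and
\begin{equation}\label{lip}
|h(f)-h(g)|\le C|f-g|\,(|f|+|g|)^{\a-1}.
\end{equation}
\end{lem}

The proof is a maximum principle. It plays the role of the Choquet--Deny argument in the renewal theory behind \cite{K,GL}.

\begin{proof}
{\bf Step 1.} There is $\psi\in\C$ with $|\psi|=1$ and the following property. For every $\eta>0$ there are $t_0,c>0$ such that, for peaked $f$ with $|f|=1$ and all $t\ge t_0$,
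\begin{equation}\label{hit}
\P\big[\,|f_k-t\psi(\cdot-x)|\le\eta t\mbox{ for some }k,x\big]\ge ct^{-\a}.
\end{equation}

We may assume $f(0)\ge\theta$. Take $0<a<1<b$ in the support of $A$. Let $V=b$ on a large cube and $V=a$ elsewhere. The operator $H=VP$ on $\ell^1$ is a finite rank perturbation of $aP$, and its spectral radius is $\rho>1$. Hence $H^2$ is quasi-compact, and it is irreducible and aperiodic on the even sites. By the Perron--Frobenius theorem, $\rho^{-2k}H^{2k}f\to\langle\psi^*,f\rangle\psi$ uniformly in $f$. Here $\psi$ and the bounded function $\psi^*$ are positive on the even sites. In particular $c\le\langle\psi^*,f\rangle\le C$.

Change the multiplier from $a$ to $b$ at one remote even site $z$, at one even time. Starting from $\psi$, this multiplies the limit by $1+(b/a-1)\psi(z)\psi^*(z)$. This factor exceeds $1$ and is as close to $1$ as we wish. With a bounded number of well separated changes we therefore find, for each large $t$, a deterministic environment of length $k\le C\log t$ that brings $f$ within $\eta t/4$ of $t\psi$.

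Condition the true environment to be close to this one on a large finite box. Choose the box so that mass starting within distance $k$ of its complement cannot meet a multiplier $b$. The conditional mean of that mass stays below $1$. By Markov's inequality, \eqref{hit} holds on any bounded interval $[t_0,t_1]$, if $t_0$ is large.

For larger $t$ put $u=t/t_0$. The ladder chain exceeds the mass $u$ with probability at least $cu^{-\a}$. Suppose that it does so without visiting a peaked state with mass in $[u/K,u]$. Decompose according to the last peaked state with mass at most $u$. By Lemma \ref{lem:basic}(b) and \eqref{up}, this event has probability at most
$$C\sum_j\E\big[(|F_j|/u)^4;|F_j|<u/K\big]\le CK^{\a-4}u^{-\a}.$$
For large $K$ such a visit thus has probability at least $cu^{-\a}/2$. The strong Markov property and the case $t_1=Kt_0$ give \eqref{hit}.

\medskip
{\bf Step 2.} Let $\mathcal H$ be the space of translation invariant functions $D$ on $\C$ such that $D(0)=0$, $D$ satisfies \eqref{lip}, and for some $u>0$ we have $D(f)=\E D(f_\sigma)$ whenever $\sigma\le\tau_u$.

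If $\phi$ is bounded, Lipschitz and zero on $[0,u]$, then $G_\phi(f)=\E\phi(W(f))$ belongs to $\mathcal H$. Indeed, the identity is the Markov property, and \eqref{lip} follows from \eqref{up} and $\E[W(\d_x);E]\le C\P[E]^{1-1/\a}$. Fix one such $G=G_\phi$, with $\phi\ge0$ and $\phi=1$ near infinity. We claim that for each $D\in\mathcal H$ there is $\ell\in\R$ with
\begin{equation}\label{ratio}
D(f)=\ell G(f)+o(|f|^\a),\qquad |f|\to0 .
\end{equation}

On small peaked $f$ we have $G(f)\asymp|f|^\a$. Let $\ell$ be the lower limit of $D/G$ along such $f$, and put $D'=D-\ell G$. For $f$ not peaked, $D'(f)=\E D'(F_1)$ and $\E|F_1|^\a\le\frac12|f|^\a$. Hence a negative lower limit of $D'(f)/|f|^\a$ would be at least half of itself. Therefore
\begin{equation}\label{pos}
\liminf_{|f|\to0}D'(f)/|f|^\a\ge0 .
\end{equation}

Suppose that $D'(t\psi)\ge ct^\a$ along a sequence $t\to0$. By \eqref{lip}, the same bound with $c/2$ holds within distance $\eta t$ of the translates of $t\psi$, for small $\eta$. Start from a peaked $f$ with $|f|\le t/t_0$. By \eqref{hit} and \eqref{up}, this set is reached before $\tau_{Kt}$ with probability at least $c(|f|/t)^\a$, if $K$ is large. Stop at the earlier of the two times. By \eqref{pos} and \eqref{over},
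$$D'(f)\ge(c'-o_t(1))|f|^\a .$$
This contradicts the choice of $\ell$. So $D(t\psi)/G(t\psi)\to\ell$. The same argument for $-D$ shows that $\ell$ is also the upper limit along peaked $f$. Now \eqref{pos} for $\pm D'$ is \eqref{ratio}.

\medskip
{\bf Step 3.} Apply \eqref{ratio} to $D(f)=G(af)$. Since $G(t\d_0)\asymp t^\a$, the constant is $a^\a$. By \eqref{lip} and separability, $t^{-\a}G(tf)$ converges for all $f$ along some sequence $t\to0$. The limit $h_0$ is $\a$-homogeneous. By \eqref{over} it belongs to $\mathcal H$, with arbitrary $u$. Applying \eqref{ratio} to $h_0$, we get $G_\phi=\ell(\phi)h_0+o(|f|^\a)$ for every $\phi$.

Let $D=G_\phi-\ell(\phi)h_0$. Choose a small $u$ such that $|D|\le\eta h_0$ on peaked functions of mass at most $u$. Stop the ladder chain when it is peaked or has mass above $u$. Then $\E|f_\sigma|^4\le|f|^4$ by Lemma \ref{lem:basic}(b), and so
$$|D(f)|\le\eta\E h_0(f_\sigma)+C\E\big[|f_\sigma|^\a;|f_\sigma|>u\big]\le\eta h_0(f)+C_\eta|f|^4 .$$
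Finally take $1_{(1+\eta,\8)}\le\phi\le1_{(1,\8)}$. Then $G_\phi(f/t)\le\P[W(f)>t]\le G_\phi((1+\eta)f/t)$. Hence $\ell(\phi)$ converges as $\eta\to0$, and \eqref{rel} holds with a multiple $h$ of $h_0$.
\end{proof}

We collect some consequences. Clearly $c\|f\|_\8^\a\le h(f)\le C|f|^\a$ and $\lambda_n=h(p_n)>0$. Since $h(f)=\E h(F_1)$, Lemma \ref{lem:basic} shows that $\lambda_n\to0$. By uniform integrability $\P[W(f)\ge|f|/2]\ge c$. Restarting at $\tau_t$, as in \cite{BD}, we get
\begin{equation}\label{relM}
\P[M(f)>t]\le C\P[W(f)>t/2]\le Ch(f)t^{-\a}+C(|f|/t)^4 .
\end{equation}

Put $\LL_N(f)=\E e^{-W_N(f)}$ for $N\le\8$. Then
\begin{equation}\label{hL}
K_\a h(f)=\lim_{t\to\8}t^\a\big(\LL_\8(f/t)-1+|f|/t\big).
\end{equation}
So $h$ is convex on each parity class, and $h(P^mf)\le\lambda_m|f|^\a$.

Next we compute the effect of one layer of multipliers. Order $\Z^d$ lexicographically. Let $B$ be a field with independent coordinates, independent of the environment, defined as follows. For $x<0$, $B(x)$ has the law of $A$. For $x>0$, $B(x)=1$. Finally $B(0)=1+U(\wt A-1)$, where $U$ has density $2(1-u)$ on $[0,1]$, and $\wt A$ is independent of $U$ with the law of $A$ biased by $(A-1)^2$. All positive and negative moments of $B(x)$ are finite.

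Put $\mathsf v=\frac12\mathrm{Var}A$. Let $f\in\C$ be finitely supported and $g=Pf$. Switching on the multipliers one at a time, and using Taylor's formula with integral remainder, we obtain
\begin{equation}\label{layer}
\LL_{N+1}(f)-\LL_N(g)=\mathsf v\sum_xg(x)^2\,\E\big[W_N^2\,e^{-W_N(B\,g(x+\cdot))}\big].
\end{equation}
For finitely supported $w\in\C$ with $w(0)>0$ define
$$\Phi_t(w)=t^{\a-2}W^2e^{-W(w)/t},\qquad \K(w)=\frac{\mathsf v}{K_\a}\lim_{t\to\8}\E\Phi_t(Bw).$$
The limit exists by \eqref{hL}, because each term in \eqref{layer} is a difference of two averages of $\LL_N$. The function $\K$ is convex, nonincreasing and homogeneous of degree $\a-2$. Since $W(w)\ge w(0)W$, \eqref{up} and the Cauchy--Schwarz inequality give, for $w(0)\ge1$ and $w'\ge0$,
\begin{equation}\label{Kb}
\K(w)\le C,\qquad \K(w)-\K(w+w')\le C|w'|^{\a/2}.
\end{equation}
From \eqref{hL} and \eqref{layer},
\begin{equation}\label{gap}
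0\le h(f)-h(Pf)=\sum_xg(x)^\a\,\K\Big(\frac{g(x+\cdot)}{g(x)}\Big)\le C\|f\|_\a^\a .
\end{equation}

\section{Passage times}\label{sec:pass}
From now on we use logarithmic scales:
$$n(r)=\lceil e^{2r/d}\rceil,\qquad \eps(r)=\a\lambda_{n(r)},\qquad T_y=\inf\{k:W_k>e^y\}.$$
Let $\1_r$ be the indicator of the even sites $x$ with $|x|\le e^{r/d}$.

The large parameter is $s$. The numbers $a,r,y$, with or without indices, lie in $[0,Ks]$ for a fixed $K$. We write $y\prec r$ if $r-y\ge\d s$ for some fixed $\d>0$. The symbol $O_*$ denotes a quantity bounded in absolute value by $Ce^{-\kappa s}$, where $\kappa>0$ may depend on the fixed parameters. A quantity is \emph{tiny} if it is $O(\exp(-e^{\kappa s}))$. For instance, if $r'\prec r$, the probability that the random walk covers a distance of order $e^{r/d}$ in $n(r')$ steps is tiny.

An event $E\in\F_{T_y}$ contained in $\{T_y<\8\}$ is \emph{negligible} if $e^{\a y}\P[E]=O_*$. By \eqref{up}, \eqref{over} and the Cauchy--Schwarz inequality, it then satisfies
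$$\sup_tt^\a\E[\om(W/t);E]\le C\E[W_{T_y}^\a;E]=O_* .$$

For an $\F_{T_y}$-measurable variable $\Theta$ put $\wh\E\Theta=\E[h(Z_{T_y})\Theta]$. By Lemma \ref{lem:h} this does not change when $y$ is increased, and $\wh\E1=C_+$.

\subsection{The rate of long pauses}
\begin{lem}\label{lem:haz}
Let $r_-\prec r\prec r_+$ and $n=n(r)$. Then
\begin{equation}\label{crude}
\wh\E1_{\{T_y>n\}}\le C(1+y)\eps(r_-)+O_* .
\end{equation}
Let further $y_0\prec y_1\prec y_2$, and let $\Theta$ be $\F_{T_{y_0}}$-measurable with $0\le\Theta\le e^{o(s)}$. Put $l=y_2-y_1$, $\bar q=\wh\E\Theta$ and $q_i=\wh\E[\Theta;T_{y_i}\le n]$. Then
$$l\eps(r_+)\big(q_2-o(\bar q)\big)+O_*\le q_1-q_2\le l\eps(r_-)\big(q_1+o(\bar q)\big)+O_* .$$
\end{lem}

\begin{proof}
{\bf Step 1.} Put $m=n(r_-)$ and $N=n(r_+)$. We show that
\begin{equation}\label{star}
\lambda_NW_n^\a-\mathcal R\le h(Z_n)\le\lambda_mW_n^\a+\mathcal R,\qquad\mbox{where } \mathcal R\ge0,\ \E[\mathcal R;T_y>n]=O_* .
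\end{equation}
By \eqref{gap}, $h(Z_n)\le h(P^mZ_n)+Cm\|Z_n\|_\a^\a$, and Lemma \ref{lem:spread} gives the upper bound. By \eqref{lip} and the gradient estimate for $p_N$,
$$h(Z_n)\ge h(P^NZ_n)\ge\lambda_NW_n^\a-CW_n^{\a-1}\sum_xZ_n(x)\frac{1+|x|}{\sqrt N}.$$
The sites with $|x|>(nN)^{1/4}$ carry a tiny expected mass, and $\E[W_n^\a;T_y>n]\le C(1+y)$. This proves \eqref{star}. Since $\wh\E1_{\{T_y>n\}}=\E[h(Z_n);T_y>n]$, it proves \eqref{crude} too.

\medskip
{\bf Step 2.} We may assume $\Theta\le1$. Let $E=\{T_{y_1}\le n<T_{y_2}\}$ and $S=\E[\Theta W_n^\a;E]$. We have $q_1-q_2=\E[\Theta h(Z_n);E]$. By \eqref{star} it remains to prove that
\begin{equation}\label{S}
\a l\big(q_2-o(\bar q)\big)+O_*\le S\le\a l\big(q_1+o(\bar q)\big)+O_* .
\end{equation}
Lemma \ref{lem:basic}(c) and \eqref{relM}, applied at $T_{y_0}$, together with \eqref{over}, give
\begin{equation}\label{relover}
e^{(\a-5)y_i}\E\big[\Theta W_{T_{y_i}}^5\big]\le C\bar q+O_*,\qquad i=1,2 .
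\end{equation}

Let $t=e^{y_2}$ and $\Xi(f)=|f|^\a+\a h(f)\log(t/|f|)$. For $0<|f|\le t$ and $\eta>0$,
\begin{equation}\label{Xi}
\big|\E(W(f)\wedge t)^\a-\Xi(f)\big|\le\eta\,\Xi(f)+C_\eta h(f).
\end{equation}
To see this, scale to $|f|=1$ and integrate \eqref{rel} above a large constant $u$. The remaining part is $\E(W(f)\wedge t\wedge u)^\a$. If $h(f)$ is small, it is close to $1$ by Lemma \ref{lem:basic}(a). Otherwise it is at most $C_\eta h(f)$.

We compute $\E[\Theta(W\wedge t)^\a;T_{y_1}\le n]$ in two ways. Conditioning at $T_{y_1}$ and using \eqref{relover} and \eqref{Xi}, we find $\a l(q_1+o(\bar q))+O_*$. On the other hand, the event $\{T_{y_2}\le n\}$ contributes $O(\bar q)+O_*$. On $E$ we condition at time $n$ and use \eqref{Xi} again. Hence
$$S+\a\E\big[\Theta h(Z_n)\log(t/W_n);E\big]=\a l\big(q_1+o(\bar q)\big)+O_* .$$
Since $w^\a\log(e^{y_1}/w)\le Ce^{\a y_1}$, the expectation on the left lies between $0$ and $l(q_1-q_2)+C\bar q+O_*$. This gives \eqref{S}.
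\end{proof}

\subsection{Survival over a flat background}
We now run $Z_k$ and a second solution $g_k$ in the same environment. The first lemma says that distant mass takes no part in a fast burst.

\begin{lem}\label{lem:far}
Let $g\in\C$ vanish on $\{|x|\le e^{r/d}\}$, with $|g|\le e^{a+o(s)}$, and let $r'\prec r$. If $a\prec a'$, then the event $\{T_y\le n(r'),\ |g_{T_y}|>e^{a'}\}$ is negligible. If $a\prec y$, then
\begin{equation}\label{far}
\sup_tt^\a\E\big[\om(W/t)\,\om(W(g)/t)^{1/2};T_y\le n(r')\big]=O_* .
\end{equation}
\end{lem}

\begin{proof}
Up to time $n(r')$, kill $Z$ on leaving the ball of radius $\frac12e^{r/d}$, and kill $g$ on entering it. The killed processes are independent, and the lost masses have tiny means. By \eqref{up} and Doob's inequality, the event has probability at most $Ce^{-\a y}|g|e^{-a'}$ plus a tiny term.

For \eqref{far} choose $a\prec a'\prec y$. Off the negligible event, apply the Cauchy--Schwarz inequality and then \eqref{up} at time $T_y$. This gives the bound $Ce^{\a(a'-y)/2}$.
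\end{proof}

Call $g$ an \emph{$r$-ball} if it has the same support as $\1_r$ and $\log g=o(s)$ uniformly there. For such $g$ we have $\Phi_t(g)\le e^{o(s)}t^\a\om(W/t)$. The next lemma says that slow growth is lost in the background, and that the ratio $W(g)/W$ is decided soon after $W_k$ exceeds $|g|$.

\begin{lem}\label{lem:ball}
Let $g$ be an $r$-ball.
\begin{itemize}
\item[(a)] If $y\prec r'\prec r$, then $\sup_t\E[\Phi_t(g);T_y>n(r')]=O_*$.
\item[(b)] If $r\prec y$, there is an $\F_{T_y}$-measurable $R\in[g(0),\8]$, infinite on $\{T_y=\8\}$, such that uniformly in all $t$ with $y\prec\log t$,
$$\E\big|\Phi_t(g)-t^{\a-2}W^2e^{-RW/t}\big|=O_* .$$
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $n=n(r')$, and suppose that both gaps are at least $\d s$. Put $\rho=e^{-\d s/4}$ and $\zeta=(Z_n-\rho g_n)^+$. Let $W'$ be the final mass of $\zeta$, evolved from time $n$. Then $W\le\rho W(g)+W'$.

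On $\{W\le2\rho W(g)\}$ we have $\Phi_t(g)\le t^{\a-2}W^2e^{-W/(2\rho t)}$, and the mean of this is at most $C\rho^{2-\a}$. Otherwise $W\le2W'$. By \eqref{up} it is therefore enough to show that
$$\E\big[W_n^{\a-1}|\zeta|;T_y>n\big]=O_* .$$
Take $\d'$ much smaller than $\d$, and split the sites into three groups.

The sites where $Z_n(x)>W_ne^{-r'+\d's}$ contribute at most $ne^{-(\a-1)\d's}\|Z_n\|_\a^\a$, because $\a-1=2/d$. Here Lemma \ref{lem:spread} applies. The sites with $|x|>\sqrt n\,e^{\d's}$ carry a tiny expected mass.

At any other site, $\zeta(x)>0$ forces $g_n(x)<e^{-\d s/2}$. For the initial condition $1$, the value at $(n,x)$ has the law of $AW_{n-1}$, with independent factors. Restricting the initial condition to the ball changes this value by an amount with tiny mean. So by Lemma \ref{lem:basic}(d), the decreasing event $\{g_n(x)<e^{-\d s/2}\}$ has probability at most $e^{-c\d s}$. By the Harris inequality, for $q<\a$ the third group contributes at most
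$$Ce^{(\a-q)y}\,e^{(d+1)\d's}\,e^{-c\d s}\,\E W_n^q .$$
This is $O_*$ if $\d'$ and $\a-q$ are small.

\medskip
(b) {\bf Step 1.} Let $b=\d's$, with $\d'$ small. We show that we may assume
\begin{equation}\label{gsmall}
|g_{T_r}|\le e^{r+5b}.
\end{equation}
Split $g$ into $g\1_{2b}$ and the shells $g^j=g(\1_{(j+1)b}-\1_{jb})$, $2\le j\le r/b$. By (a) we may discard the events $\{T_{(j-2)b}>n((j-1)b)\}$. By Lemma \ref{lem:far} we may also assume that the mass of $g^j$ at time $T_{(j-2)b}$ is at most $e^{(j+2)b}$. By \eqref{up}, the probability that all this happens and that the mass of $g^j$ later exceeds $u$ is at most $Ce^{4\a b}u^{-\a}$. The same bound holds for $g\1_{2b}$. Thus \eqref{gsmall} fails only on a further negligible event.

\medskip
{\bf Step 2.} Consider
$$D_k=\sum_{x,x'}\big|Z_k(x)g_k(x')-Z_k(x')g_k(x)\big| .$$
In one step these determinants are averaged by $P\otimes P$ and then multiplied by $A_{k+1}(x)A_{k+1}(x')$. They vanish on the diagonal, and off the diagonal the multiplier has mean one. Hence $D_k$ is a supermartingale. This is the cancellation behind the Lindstr\"om--Gessel--Viennot formula.

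Under \eqref{gsmall} we have $D_{T_r}\le e^{2r+11b}$. So the probability that $T_r<\8$, \eqref{gsmall} holds and $D_{T_y}>e^{2y-b}$ is at most
$$Ce^{-\a r}e^{2r+12b-2y}=Ce^{-\a y}\,e^{-(2-\a)(y-r)+12b}.$$
Since $\a<2$, this event is negligible for small $\d'$. The event $\{T_y=\8\}$ contributes at most $C(e^y/t)^{2-\a}$ to $\E\Phi_t(g)$.

Put $R=\8$ on all the discarded events, and $R=|g_{T_y}|/W_{T_y}$ otherwise. In the second case,
$$|g_{T_y}-RZ_{T_y}|\le D_{T_y}/W_{T_y}\le e^{y-b}.$$
The difference in (b) is then at most $e^{o(s)}t^\a\om(W/t)\,\om((W(g)-RW)/t)^{1/2}$. By the Cauchy--Schwarz inequality and \eqref{up} at time $T_y$, its mean is at most $e^{o(s)-\a b/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Put $\nu(r)=\K(\1_r)$. Both $\nu$ and $\eps$ are bounded and nonincreasing.

\medskip
{\bf Step 1.} We express $\nu$ by means of $\wh\E$. Integration of \eqref{rel} and \eqref{up} gives, for all $R,t>0$,
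$$\Big|t^{\a-2}\E\big[W(f)^2e^{-RW(f)/t}\big]-\a\Gamma(2-\a)R^{\a-2}h(f)\Big|\le\eta R^{\a-2}h(f)+C_\eta t^{\a-2}|f|^2 .$$
Outside an event of probability $O_*$, the function $B\1_r$ is an $r$-ball. That event contributes $O_*$, because $\E[\Phi_t(B\1_r)|B]\le CB(0)^{\a-2}$. We therefore apply Section \ref{sec:pass} for fixed $B$, and then average over $B$.

Let $\Theta_r=R^{\a-2}$, with $R$ given by Lemma \ref{lem:ball}(b) at a level $y_0\succ r$. Put
$$\mu_r(E)=\frac{\mathsf v}{K_\a}\E[\Phi_t(B\1_r);E].$$
Let $y_0\le y\prec\log t$ and $E\in\F_{T_y}$. Conditioning at $T_y$, we obtain
\begin{equation}\label{rep}
\mu_r(E)=(K_1+o(1))\,\wh\E[\Theta_r;E]+O_*,\qquad \nu(r)=(K_1+o(1))\,\wh\E\Theta_r+O_* ,
\end{equation}
where $K_1=\mathsf v\a(\a-1)$. The second formula follows from the first by letting $t\to\8$. In particular the total mass of $\mu_r$ is $(1+o(1))\nu(r)+O_*$. Note that the measures $\mu_r$ decrease with $r$.

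\medskip
{\bf Step 2.} Fix $0<3\d'<\d\le1$. Put $s_+=(1+\d)s$, $s_-=(1-3\d')s$ and $t=e^{4s}$. We prove that
\begin{align}
\nu(s)-\nu(s_+)&\ge(\d-3\d')\,s\eps(s_+)\big(\nu(s_+)-o(\nu(s))\big)-o(\nu(s))+O_*,\label{L}\\
\nu(s)-\nu(s_+)&\le(\d+3\d'+o(1))\,s\eps(s_-)\nu(s_-)+o(\nu(s_-))+O_* .\label{U}
\end{align}

For \eqref{L} take $y_1=s+\d's$, $y_2=s_+-2\d's$ and $n=n(s_+-\d's)$. By Lemma \ref{lem:ball}(a), $\mu_{s_+}$ gives mass $O_*$ to $\{T_{y_2}>n\}$. Therefore
$$(1+o(1))\nu(s_+)+O_*\le\mu_s(T_{y_2}\le n)\le\mu_s(T_{y_1}\le n)\le(1+o(1))\nu(s)+O_* .$$
Now use \eqref{rep} and the lower bound of Lemma \ref{lem:haz} for $\Theta_s$.

For \eqref{U} take $y_1=s-2\d's$, $y_2=s_++\d's$ and $n=n(s-\d's)$. The measure $\mu_s-\mu_{s_+}$ gives mass $O_*$ to $\{T_{y_1}>n\}$ by Lemma \ref{lem:ball}(a), and to $\{T_{y_2}\le n\}$ by \eqref{far}. On $\{T_{y_1}\le n<T_{y_2}\}$ we bound it by $\mu_{s_-}$. Then we use \eqref{rep} and the upper bound of Lemma \ref{lem:haz} for $\Theta_{s_-}$.

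\medskip
{\bf Step 3.} We relate $\eps$ to $\nu$. Let $s=\frac d2\log n$ and $w_x=p_n(x+\cdot)/p_n(x)$. By \eqref{gap},
\begin{equation}\label{dl}
\lambda_{n-1}-\lambda_n=\sum_xp_n(x)^\a\K(w_x).
\end{equation}
The sites with $|x|>\sqrt n\log n$ contribute $O(n^{-2})$. For the other sites, the local limit theorem gives $w_x=1+o(1)$ on the support of $\1_{(1-\d)s}$. So $\K(w_x)\le(1+o(1))\nu((1-\d)s)$.

If $|x|\le K\sqrt n$, then also $w_x\le C_K$, and the mass of $w_x$ outside the support of $\1_{(1+\d)s}$ is tiny. By \eqref{Kb} we get $\K(w_x)\ge c_K\nu((1+\d)s)+O_*$. By convexity of $\K$ along the line through $\1_{(1-\d)s}$ and $\1_{(1+\d)s}$, we also get
\begin{equation}\label{Klow}
\K(w_x)\ge(1-o(1))\nu((1-\d)s)-C_K\big[\nu((1-\d)s)-\nu((1+\d)s)\big]+O_* .
\end{equation}
Since $\lambda_n\to0$, summing \eqref{dl} gives
\begin{equation}\label{apr}
c\int_{2s}^\8\nu+O_*\le\eps(s)\le C\int_{s/2}^\8\nu+O_* .
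\end{equation}

\medskip
{\bf Step 4.} We show that $b(s)=s^2\nu(s)$ is bounded. By \eqref{apr}, $s\eps(2s)\ge cb(8s)+O_*$. If $b(8s)\ge K$, then \eqref{L} with $\d=1$ gives $\nu(2s)\le(C/K+o(1))\nu(s)+O_*$. So for large $K$ and $s$,
$$b(8s)\le\max\{K,\ \tfrac12b(s)+1\}.$$
Hence $\nu(s)\le Cs^{-2}$ and $\eps(s)\le C/s$.

\medskip
{\bf Step 5.} We show that $s^3\nu(s)$ is unbounded. Suppose not. Then $\eps(s)=O(s^{-2})$. Put $s_j=2^j$, $g^j=\1_{2s_j}-\1_{s_j}$ and
$$E_j=\big\{T_{4s_j}\le n(s_j/2),\ |g^j_{T_{4s_j}}|\le e^{3s_j}\big\}.$$
By \eqref{crude} and Lemma \ref{lem:far},
$$\lim_{t\to\8}t^\a\P[W>t,E_j^c]=\wh\E1_{E_j^c}\le C/s_j .$$
By \eqref{up}, $t^\a\P[E_j,W(g^j)>t/s_j]\le Cs_j^\a e^{-\a s_j}$.

Choose $j_0$ such that both bounds, summed over $j\ge j_0$, give less than $C_+/4$ in total. Then choose $K$ with $t^\a\P[W(\1_{s_{j_0}})>Kt]\le C_+/4$. For every $r$,
$$\liminf_{t\to\8}t^\a\P\big[W>t,\ W(\1_r)\le(K+2)t\big]\ge C_+/2 .$$
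By Jensen's inequality in $B$, this implies $\inf_r\nu(r)>0$, which contradicts Step 4.

\medskip
{\bf Step 6.} We prove that $\nu$ is regular. Let $\nu_j=\nu((1+\d)^j)$. By \eqref{U} and Step 4, for a suitable small $\d$ and all large $j$,
$$\nu_j-\nu_{j+1}\le\tfrac18\nu_{j-1}+\exp(-\kappa(1+\d)^j).$$
By Step 5, the sequence $(1+\d)^{3j}\nu_j$ has arbitrarily late records. At such a record $\nu_j\ge\frac12\nu_{j-1}$ and $\nu_j\ge(1+\d)^{-3j}$. By induction, $\nu_{i+1}\ge\frac12\nu_i$ for all $i\ge j$.

Therefore $\nu(s/2)\le C\nu(s)$ and $\nu(s)\ge s^{-C}$ for large $s$. All terms $O_*$ are now $o(\nu(s))$, and \eqref{U} gives, for every $\d\in(0,1]$,
\begin{equation}\label{slow}
0\le\nu(s)-\nu((1+\d)s)\le(C\d+o(1))\nu(s).
\end{equation}
Let $\d\to0$ and then $K\to\8$ in Step 3. We obtain $\lambda_{n-1}-\lambda_n\sim J\nu(s)/n$, and so
$$\eps(s)\sim K_0I(s),\qquad\mbox{where }I(s)=\int_s^\8\nu,\quad K_0=\frac{2\a J}d .$$

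\medskip
{\bf Step 7.} Take $\d'=\d^2$ in \eqref{L} and \eqref{U}. In view of \eqref{slow},
\begin{equation}\label{ode}
\nu(s)-\nu(s_+)=(1+O(\d))K_0\int_s^{s_+}I\nu+o(\nu(s)).
\end{equation}
Sum this along the sequence $(1+\d)^js$, use Step 4 and let $\d\to0$. The result is $\nu(s)=\frac12K_0I(s)^2+o(s^{-2})$.

Consequently, if $s$ is large and $b(s)$ is below a small constant, then $K_0sI(s)\le\frac12$. In that case \eqref{ode}, with a fixed small $\d$, gives $b(s_+)\ge(1+\d)^2(1-\d)b(s)\ge b(s)$. In all cases $b(s_+)\ge\frac12b(s)$. Hence $\liminf b(s)>0$, and $-I'\sim\frac12K_0I^2$. Integrating, $I(s)\sim2/(K_0s)$. Thus
\begin{equation}\label{final}
\eps(s)\sim\frac2s,\qquad \nu\Big(\frac d2\log n\Big)\sim\frac{\mathfrak c}{\log^2n}.
\end{equation}
Since $\a d=d+2$, the theorem follows.\qed

\section{Applications of Theorem \ref{thm:main}}\label{sec:app}
We call a probability $\wt\P$ a \emph{decreasing tilt} if its density is a nonincreasing function of the environment. By the Harris inequality, $\wt\E Y\le\E Y$ for nonnegative increasing $Y$. In particular \eqref{up} and the upper bound \eqref{relM} hold under $\wt\P$.

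\begin{lem}\label{lem:comp}
Let $\phi(z)=z^2e^{-z}$, or let $\phi$ be Lipschitz, zero near $0$ and constant near $\8$. For a decreasing tilt $\wt\P$, $f\in\C$ and $N\le\8$,
$$\wt\E|\phi(W_N(f))|\le C\big(\om(|f|)+h(f)\big).$$
If the density has $L^2$ norm at most $K$, then for every $\eta>0$,
$$\wt\E\big|\phi(W_N(f))-\phi(|f|)\big|\le\eta\,\om(|f|)+C_{\eta,K}h(f).$$
\end{lem}

\begin{proof}
By \eqref{relM}, for $u\ge1$,
$$\wt\E\big[\om(M(f));M(f)>u|f|\big]\le Ch(f)+Cu^{-2}\om(|f|).$$
This gives the first claim. It reduces the second one to the event $\{M(f)\le u|f|\}$, with a large fixed $u$. On this event the difference is at most $C_u\om(|f|)\le C_u|f|^\a$, which suffices unless $h(f)/|f|^\a$ is small. In that case $W_N(f)/|f|$ is close to $1$ in $\P$-probability by Lemma \ref{lem:basic}(a), and hence also in $\wt\P$-probability.
\end{proof}

\subsection{Tails at finite times}
\begin{proof}[Proof of Theorem \ref{thm:finite}]
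Let $s=\frac d2\log n$ and $q(y)=\wh\E1_{\{T_y\le n\}}$. By \eqref{crude} and \eqref{final}, $q(\d s)=C_++O(\d)+o(1)$. Apply Lemma \ref{lem:haz} with $\Theta=1$ on consecutive intervals of length $\d s$, and let $\d\to0$. We obtain
\begin{equation}\label{q}
q(us)\to C_+e^{-2u},\qquad u>0 .
\end{equation}

Here $\log t/s\to u=2\gamma/d$. Let $\phi$ be a Lipschitz approximation of $1_{(1,\8)}$, and put $y_\pm=(u\pm\d)s$. By \eqref{rel} at time $T_{y_-}$,
$$t^\a\E[\phi(W/t);T_{y_-}\le n]=q(y_-)\int_0^\8\phi(z)\a z^{-\a-1}dz+o(1).$$
We compare this with $t^\a\E\phi(W_n/t)$. On $\{T_{y_-}>n\}$ we have $\phi(W_n/t)=0$. The event $\{T_{y_+}\le n\}$ contributes $O_*$. On the remaining event, Lemma \ref{lem:comp} at time $n$ bounds the difference by $C\eta+C_\eta(q(y_-)-q(y_+))$. Let $\d\to0$ and then $\eta\to0$. This proves the first claim.

By dominated convergence,
$$s^{-1}\E(W_n\wedge e^{Ks})^\a\to\a C_+\int_0^Ke^{-2u}du .$$
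It remains to bound the larger values. The function $Z_n$ is supported in a ball of radius $n$. So by \eqref{lip} and \eqref{final},
$$h(Z_n)\ge h(P^{n^3}Z_n)\ge(\lambda_{n^3}-Cn^{-1/2})W_n^\a\ge cW_n^\a/s .$$
Since $h(Z_n)$ is a martingale, $s^{-1}\E[W_n^\a;W_n>e^{Ks}]\le Cq(Ks)$. By \eqref{q} this is small for large $K$. Hence $\E W_n^\a\sim\a C_+s/2$.
\end{proof}

\subsection{Stable limits}
Put $\Lambda_N(f)=e^{|f|}\LL_N(f)\ge1$. We estimate the contribution of one layer to $\log\Lambda$.

\begin{lem}\label{lem:step}
Let $f\in\C$ be finitely supported, $k\ge1$, $N\le\8$, $g=P^kf$ and
$$\partial=\log\Lambda_{N+1}(P^{k-1}f)-\log\Lambda_N(g)\ge0 .$$
\begin{itemize}
\item[(a)] If $\|g\|_\a$ is small enough, then $\partial\le C\|g\|_\a^\a$.
\item[(b)] If $k$ is large, $|f|\le\log^2k$ and $N\ge k/\log^4k$, then $\partial\log^2k\le C\|g\|_\a^\a+C/k$.
\item[(c)] If in addition $\Lambda_{N+1}(2P^{k-1}f)\le K$, then uniformly as $k\to\8$,
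$$\partial\log^2k=(K_\a\mathfrak c+o(1))\|g\|_\a^\a+O(1/k).$$
\end{itemize}
\end{lem}

\begin{proof}
{\bf Step 1.} In the term $x$ of \eqref{layer}, the factor $g(x)^2W_N^2e^{-B(0)g(x)W_N}$ is at most $C(1+B(0)^{-2})\om(g(x)W_N)$. This bound is increasing, while the rest of the exponential is decreasing. By the inequalities of Harris and Jensen, the term is at most $Cg(x)^\a e^{g(x)}\LL_{N+1}(P^{k-1}f)$. This proves (a).

For (b) and (c) put $s=\frac d2\log k$, and fix a small $\d>0$. By the same bound, the sites with $g(x)<e^{-(1+\d^2)s}$ contribute $k^{-1}O_*$ to $\partial$. Take any other site, translate it to $0$, and put $t=1/g(0)$ and $w=tg$. We use the scales
$$r_0\prec y_1\prec r'\prec r\prec y_2\prec\log t\prec y_3 ,$$
where $r_0,y_1,r',r,y_2$ equal $(1-j\d)s$ for $j=5,4,3,2,1$, and $y_3=(1+\d)s$. Put $m=n(r')$ and $l=e^{r/d}$. The gradient estimate for $p_k$ shows that $w=1+o(1)$ on the even sites with $|x|\le3l$.

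\medskip
{\bf Step 2.} We separate the distant mass. Write $Bw=w^0+w^1+w^2$, with the three parts supported on $|x|\le l$, on $l<|x|\le3l$ and on $|x|>3l$. Let $\mathcal B=[1,m]\times\{|x|\le2l\}$. Let $S$ be the contribution to $W_N(w^2)/t$ of the paths that avoid $\mathcal B$.

We make two changes. First, replace $W_N(w^2)/t$ by $S$. Second, in the evolution of $Z$ and $w^0$ up to time $m$, replace the multipliers outside $\mathcal B$ by independent copies. Both changes involve only paths that cover a distance $l$ in $m$ steps. So the errors are tiny, even after multiplication by $e^{|g|}=e^{O(s^2)}$.

Let $\wt\P$ have density $e^{-S}/\E e^{-S}$, where the values $B(x)$, $|x|>3l$, are included in the environment. Write $\Phi_{t,N}$ for $\Phi_t$ with $W_N$ in place of $W$. The term of \eqref{layer} becomes
$$\mathsf v\,g(0)^\a\ \E e^{-S}\ \wt\E\Phi_{t,N}(w^0+w^1).$$
The mass of $g$ in $\{|x|\le3l\}$ is $o(1)$. So the inequalities of Jensen and Harris give
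$$\LL_N(g)\le\E e^{-S}\le(1+o(1))\LL_{N+1}(P^{k-1}f),$$
and the two bounds are asymptotically equal by (a). In the same way, under the assumption of (c), the density of $\wt\P$ is bounded in $L^2$.

By \eqref{final} it remains to show that $\mathsf v\wt\E\Phi_{t,N}(w^0+w^1)/\nu(s)$ is bounded, and that under (c) it tends to $K_\a$ as $k\to\8$ and then $\d\to0$.

\medskip
{\bf Step 3.} Under $\wt\P$, the environment seen by $Z$ and $w^0$ up to time $m$ has its original law. The later environment is independent of it, and its law is a decreasing tilt. In the proof of Lemma \ref{lem:ball}, the environment after time $n(r')$ in (a), and after time $T_y$ in (b), enters only through \eqref{up}. Therefore that lemma remains valid for $\wt\P$ and $W_N$: part (a) for times at most $m$, and part (b) on $\{T_y\le m\}$. Note that on this event the conditions $T_{(j-2)b}\le n((j-1)b)$ with right side above $m$ hold automatically.

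Let $R$ be given by Lemma \ref{lem:ball}(b) for $w^0\1_{r_0}$ at a level $\prec y_1$, or for $w^0$ at a level $\prec y_2$. Put $i=1$ in the first case and $i=2$ in the second. By \eqref{rep}, \eqref{final}, Lemma \ref{lem:haz} and \eqref{relM},
\begin{align}
\E\big[R^{\a-2}h(Z_m);T_{y_i}\le m<T_{y_3}\big]&\le C\d\nu(s),\label{e1}\\
t^\a\E\big[R^{-2}\om(RW_m/t);T_{y_i}\le m\big]&\le C\nu(s).\label{e2}
\end{align}
For $\phi(z)=z^2e^{-z}$ we have $t^{\a-2}W_N^2e^{-RW_N/t}=t^\a R^{-2}\phi(RW_N/t)$. We shall apply Lemma \ref{lem:comp} at time $m$ to the function $RZ_m/t$. Its two error terms then become the left sides of \eqref{e2} and \eqref{e1}.

\medskip
{\bf Step 4.} The event $\{T_{y_1}>m\}$ contributes $O_*$ by Lemma \ref{lem:ball}(a). So does $\{T_{y_3}\le m\}$, by \eqref{up}.

On $\{T_{y_1}\le m<T_{y_2}\}$ we bound the weight by $\Phi_{t,N}(w^0\1_{r_0})$. We apply Lemma \ref{lem:ball}(b) and the first part of Lemma \ref{lem:comp}. Here the term with $\om$ is at most $t^{\a-2}\E[W_m^2;W_m\le e^{y_2}]=O_*$. By \eqref{e1} the contribution is at most $C\d\nu(s)$.

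There remains $E=\{T_{y_2}\le m<T_{y_3}\}$. On $E$ we may drop $w^1$ at a cost $O_*$. Indeed, the integrand in \eqref{far} is increasing, so it suffices to bound it under $\P$. The proof of Lemma \ref{lem:far} is not affected by the finite horizon or by the independent copies. Next we apply Lemma \ref{lem:ball}(b) to $w^0$. The first part of Lemma \ref{lem:comp}, with \eqref{e1} and \eqref{e2}, gives the bound $C\nu(s)$. This proves (b).

Under (c), the second part of Lemma \ref{lem:comp} gives
$$\Big|\wt\E\Phi_{t,N}(w^0+w^1)-t^\a\E\big[R^{-2}\phi(RW_m/t);E\big]\Big|\le(C\eta+C_{\eta,K}\d)\nu(s).$$
The same estimate holds with $\E\Phi_t(w^0)$ as the first term, by taking $\wt\P=\P$, $N=\8$ and $w^1=0$. By the argument for \eqref{rep}, $\mathsf v\E\Phi_t(w^0)\sim K_\a\K(w\1_r)\sim K_\a\nu(r)$. Let $\d\to0$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
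(a) Let $\varphi\ge0$. Let $f$ be the restriction of $(\log n)^{2/\a}n^{-d/2}\varphi(\cdot/\sqrt n)$ to one parity class. Then $|f|=o(\log^2n)$ and $\|f\|_\a^\a\le Cn^{-1}\log^2n$. Write $\log\Lambda_n(f)$ as the sum of the increments $\partial$, for $1\le k\le n$ and $N=n-k$.

By Lemma \ref{lem:step}(a), the first and the last $n/\log^3n$ terms contribute $o(1)$. Parts (a) and (b), applied to $2f$, show that $\Lambda_{n-k+1}(2P^{k-1}f)$ is bounded. So part (c) applies to the other terms, and the local limit theorem gives
$$\log\Lambda_n(f)=\frac{K_\a\mathfrak c}{\log^2n}\sum_{k\le n}\|P^kf\|_\a^\a+o(1)\to\frac{K_\a\mathfrak c}2\int_0^1\!\!\int_{\R^d}(\mathsf P_u\varphi)^\a\,dx\,du .$$
The two parity classes use disjoint multipliers, so their contributions add. Thus the Laplace transforms converge to the required limit for every nonnegative $\varphi$. Applied to positive combinations, this gives joint convergence in law for nonnegative test functions. The general case follows by linearity.

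(b) Fix $u>0$, condition on $\F_n$ and put $f=u(\log n)^{1/\a}Z_n/W_n$. The conditional Laplace transform is $\Lambda_\8(f)$. By Lemma \ref{lem:basic}(a), $\Lambda_\8(P^kf)\to1$ as $k\to\8$. So $\log\Lambda_\8(f)$ is the sum of all the increments $\partial$ with $N=\8$.

Fix $\d>0$. Recall that $W>0$ a.s. By Lemma \ref{lem:spread} and Markov's inequality, with probability tending to one $\|f\|_\a^\a\le n^{-1+\d/2}$, and all but a fraction $o(1)$ of the mass of $f$ lies in $\{|x|\le n^{1/2+\d/4}\}$. Then the terms with $k\le n^{1-\d}$ contribute $o(1)$. Moreover $\|P^kf\|_\a\le|f|\,\|p_k\|_\a$ for all $k$, with asymptotic equality uniformly in $k\ge n^{1+\d}$.

As before, Lemma \ref{lem:step}(a) and (b) for $2f$ justify the use of (c). Up to $o(1)$, the sum therefore lies between the two numbers
$$K_\a\mathfrak cJ\,u^\a\log n\sum_{k\ge n^{1\pm\d}}\frac1{k\log^2k}=\frac{4K_\a u^\a}{(d+2)(1\pm\d)}+o(1).$$
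So for each $u>0$ the conditional Laplace transform converges in probability to $\exp(4K_\a u^\a/(d+2))$. Passing to almost surely convergent subsequences, we see that the conditional laws converge to the stated stable law. Hence so do the unconditional ones.
\end{proof}

\end{document}
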